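\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}

\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbrn}{\mathbb{R}^n}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\www}{\vec{\boldsymbol{w}}}
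\newcommand{\ppp}{\vec{\boldsymbol{p}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Uniform Bounds in the Quasi-Banach Range]{Uniform Bounds for Bilinear Hilbert Transforms and Rough Bilinear Singular Integrals in the Full Quasi-Banach Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Bilinear Hilbert transform, uniform bounds, rough singular integrals, method of rotations, multiple weights}
\subjclass[2020]{Primary 42B20, 42B25}

\begin{abstract}
We prove that the bilinear Hilbert transforms
$$\mathrm{p.v.}\int_{\bbr}f_1(x-t\theta_1)f_2(x-t\theta_2)\,\frac{dt}{t}$$
map $L^{p_1}\times L^{p_2}$ to $L^p$ for all $1<p_1,p_2<\infty$ with $1/p=1/p_1+1/p_2$, uniformly over directions $\theta$ that stay away from the diagonal. This restriction on $\theta$ is necessary when $p\le1$. Uniform bounds were previously known for $p>2/3$. For $p<1$ our estimate holds in every dimension, uniformly over matrix parameters that may be singular. It is stable under averaging in the parameter and admits multiple weights. Consequently, a rough bilinear singular integral on the line whose angular part is supported away from the diagonal is bounded in the full range, provided that the angular part is odd and integrable, or has mean zero and lies in $L\log L$.
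\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns bilinear singular integrals with no angular regularity at all.
Given $\Omega\in L^1(\mathbb{S}^{2n-1})$ with mean zero and $f_1,f_2\in\mathscr{C}_c^\infty(\bbrn)$, set
$$\LL_\Omega(f_1,f_2)(x):=\mathrm{p.v.}\int_{\bbr^{2n}}\frac{\Omega(y/|y|)}{|y|^{2n}}f_1(x-y_1)f_2(x-y_2)\,dy.$$
Throughout, $1<p_1,p_2<\infty$ and $1/p=1/p_1+1/p_2$, so that $p$ ranges over $(1/2,\infty)$.

Grafakos, He, and Honz\'ik \cite{GHH} proved that $\LL_\Omega:L^{p_1}\times L^{p_2}\to L^p$ for all such exponents when $\Omega$ is bounded. Dosidis and Slav\'ikov\'a \cite{DS} showed that $\Omega\in L^q$, $q>1$, suffices when $1/p+1/q<2$. Under the condition $p_j\ge q'$, Park \cite{Park} obtained estimates with multiple weights for the maximal truncations of $\LL_\Omega$ and of its $m$-linear analogues. Both ranges shrink as $q$ decreases to $1$. On the line, Honz\'ik, Lappas, and Slav\'ikov\'a traced the unweighted loss to one direction. For $\delta>0$, write
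$$\Sigma_\delta:=\big\{\theta\in\mathbb{S}^1:|\theta_1-\theta_2|\ge\delta\big\}.$$

\begin{known}\cite{HLS}\label{thmA}
Let $n=1$ and $q>1$. If $\Omega\in L^q(\mathbb{S}^1)$ has mean zero and is supported in $\Sigma_\delta$, then $\LL_\Omega$ maps $L^{p_1}(\bbr)\times L^{p_2}(\bbr)$ to $L^p(\bbr)$.
\end{known}

In the linear theory, the step from $q>1$ to $q=1$ is made by the method of rotations \cite{CZ}. For $n=1$ and odd $\Omega$, its bilinear version reads
\begin{equation}\label{rotation}
\LL_\Omega=\frac12\int_{\mathbb{S}^1}\Omega(\theta)H_\theta\,d\theta,\qquad
H_\theta(f_1,f_2)(x):=\mathrm{p.v.}\int_{\bbr}f_1(x-t\theta_1)f_2(x-t\theta_2)\,\frac{dt}{t}.
\end{equation}
One is thus led to Calder\'on's problem of bounding the bilinear Hilbert transforms $H_\theta$ uniformly in $\theta$. Lacey and Thiele \cite{LT1,LT2} bounded each nondegenerate $H_\theta$ for $p>2/3$. Uniform estimates were found by Thiele \cite{Th}, Grafakos and Li \cite{GL}, and Li \cite{Li}. Uraltsev and Warchalski extended them as follows.

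\begin{known}\cite{UW}\label{thmB}
If $p>2/3$, then the operators $H_\theta$ with $\theta_1\theta_2<0$ are uniformly bounded from $L^{p_1}(\bbr)\times L^{p_2}(\bbr)$ to $L^p(\bbr)$. By duality, the bound is uniform over all directions when $p>1$.
\end{known}

The exponent $2/3$ is the limit of the wave packet method. Below it the model sums are unbounded \cite{La}, and so are general multipliers that are singular along a line \cite{CDO}. Hu \cite{Hu} recently obtained weak-type bounds at $p=2/3$, and Alves and Grafakos \cite{AG} disproved the restricted weak type $(1,1,1/2)$. Both boundedness and uniform boundedness for $1/2<p\le2/3$ are posed as open problems in \cite{HLS}; see also \cite{Hu}.

Our purpose is to prove the uniform bounds in this remaining range, in a form valid in all dimensions. For a real $n\times n$ matrix $B$, put $B_1:=B+I$, $B_2:=B$, and
$$T_B(f_1,f_2)(x):=\mathrm{p.v.}\int_{\bbrn}f_1(x+B_1\tau)f_2(x+B_2\tau)\frac{\tau_1}{|\tau|^{n+1}}\,d\tau.$$
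Neither $B_1$ nor $B_2$ is assumed to be invertible. For a finite complex measure $\fm$ on matrices, let $T_\fm:=\int T_B\,d\fm(B)$.

Following \cite{LOPTT}, a pair of weights $\www=(w_1,w_2)$ belongs to $A_{\ppp}$ if
$$\sup_Q\bigg(\frac1{|Q|}\int_Qv_{\www}\bigg)\prod_{j=1}^2\bigg(\frac1{|Q|}\int_Qw_j^{1-p_j'}\bigg)^{p/p_j'}<\infty,\qquad v_{\www}:=w_1^{p/p_1}w_2^{p/p_2}.$$
We write $\omega\in RH_s$ if the $L^s$ averages of the weight $\omega$ over cubes are bounded by a fixed multiple of its $L^1$ averages.

\begin{theorem}\label{mainthm}
Let $n\ge1$, $\Gamma>0$, and $1<p_1,p_2<\infty$ with $p<1$. Suppose that $\www\in A_{\ppp}$ and $v_{\www}\in RH_{1/(1-p)}$. Then, for every finite complex measure $\fm$ supported in $\{\Vert B\Vert\le\Gamma\}$ and all $f_1,f_2\in\mathscr{C}_c^\infty(\bbrn)$,
$$\big\Vert T_\fm(f_1,f_2)\big\Vert_{L^p(v_{\www})}\lesssim_{n,\Gamma,\ppp,\www}\Vert\fm\Vert\,\Vert f_1\Vert_{L^{p_1}(w_1)}\Vert f_2\Vert_{L^{p_2}(w_2)}.$$
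In particular, the operators $T_B$ with $\Vert B\Vert\le\Gamma$ are uniformly bounded from $L^{p_1}(\bbrn)\times L^{p_2}(\bbrn)$ to $L^p(\bbrn)$.
\end{theorem}

Since $L^p$ is not normed for $p<1$, the statement about $T_\fm$ is stronger than the uniform bound, and it is what the method of rotations requires.

\begin{corollary}\label{maincor}
Let $n=1$, $\delta>0$, and $1<p_1,p_2<\infty$.
\begin{enumerate}
\item The operators $H_\theta$, $\theta\in\Sigma_\delta$, are uniformly bounded from $L^{p_1}(\bbr)\times L^{p_2}(\bbr)$ to $L^p(\bbr)$.
\item Let $\Omega\in L^1(\mathbb{S}^1)$ have mean zero and be supported in $\Sigma_\delta$. If the even part of $\Omega$ belongs to $L\log L$, then $\LL_\Omega$ maps $L^{p_1}(\bbr)\times L^{p_2}(\bbr)$ to $L^p(\bbr)$.
\end{enumerate}
\end{corollary}

As $\theta$ approaches the diagonal, $H_\theta(f_1,f_2)$ tends to a multiple of the Hilbert transform of $f_1f_2$, which is generally not in $L^p$ for $p\le1$. Hence part (1) and Theorem \ref{thmB} determine exactly where uniformity holds for these exponents. Part (2) is Theorem \ref{thmA} under the original hypotheses of Calder\'on and Zygmund.

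For $n=2$, the family $T_B$ includes two-dimensional bilinear Hilbert transforms \cite{DT} and a twisted paraproduct \cite{Ko}, with a Riesz kernel, together with all degenerations between them in which $B$ stays bounded. It is shown in \cite{HLS} that Theorem \ref{thmA} fails for $n\ge2$, and it is suggested there that one should instead average operators with higher-dimensional kernels. Theorem \ref{mainthm} gives such a result. We do not treat maximal truncations, the range $p\ge1$ for $n\ge2$, or the sharp dependence on $\Gamma$.

\medskip

The proof uses no wave packets. Its core is Proposition \ref{local}, which states that two functions bounded by $N$, with bounded local averages, produce a local $L^1$ norm $O(N^\epsilon)$. As in \cite{DT,KTZ}, we pass to a triangular form with kernels $f_i(x+B_iz)$. We then split these kernels into pieces that, relative to suitable weights, have no dense rectangles of polynomial size. Such pieces have bounded Schatten $4$-norm although their Hilbert--Schmidt norm may be large, and this is exactly enough when the third function is bounded. When $B_i$ degenerates, individual rows of a kernel can be heavy without forming a dense rectangle. To obtain uniformity we let the weights of the rows change with scale and position, and we prove an energy estimate whose cost is linear in these changes.

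Several ideas come from earlier work. Sparse upper regularity and the resulting counting estimates are standard in combinatorics; see \cite{CFZ}. The decomposition into pieces without dense rectangles is in the spirit of \cite{KM,AFKLM}. Gaussian telescoping for entangled forms was developed in \cite{Du,DKST}, after \cite{Ko}. The triangular Hilbert transform was recently bounded in \cite{OA}, and to our knowledge the idea of following a nonpolynomial trace functional along the heat flow originates there. We use no result of that paper and prove the required inequality in full. The final stopping time argument is the usual one in sparse domination; compare \cite{CDO}.

\medskip

{\bf Organization.}
Section \ref{sec:prelim} introduces the triangular forms and two elementary lemmas. Section \ref{sec:main} derives Theorem \ref{mainthm} and Corollary \ref{maincor} from Proposition \ref{local}. Section \ref{sec:local} reduces that proposition to a weighted triangular estimate, Section \ref{sec:regular} reduces the latter to the energy estimate, and Section \ref{sec:energy} proves the energy estimate.

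\section{Preliminaries}\label{sec:prelim}

From now on $\Vert B\Vert\le\Gamma$. Constants may depend on $n$ and $\Gamma$, but never on $B$. All functions are Borel measurable, and $M:=4n+4$.

\subsection{Maximal inequalities}
For a cube $P\subset\bbrn$ with center $u_P$ and side $\ell(P)$, let
$$\rho_P(x):=\ell(P)^{-n}\big(1+|x-u_P|/\ell(P)\big)^{-M}.$$
On $\bbr^d$, where $d=n$ or $d=2n$, define
$$\MM^\ell\varphi(x):=\sup_{0<t\le\ell}\int|\varphi(y)|\,t^{-d}\big(1+|x-y|/t\big)^{-M}dy.$$

\begin{lemma}\label{maxlemma}
Let $0<\eta\le1/2$, $\lambda>0$, and $A\ge1$.
\begin{enumerate}
\item If $I$ runs through a grid of cubes of side $\ell$ in $\bbr^d$, then
$$\int\MM^\ell\varphi\lesssim\log(1/\eta)\int|\varphi|+\eta\sum_I|I|\sup_I|\varphi|.$$
\item If $P\subset\bbrn$ has side $\ell$, then
$$\big|\{x\in AP:\MM^\ell\varphi(x)>\lambda\}\big|\lesssim_A\frac{|P|}{\lambda}\int|\varphi|\rho_P.$$
\end{enumerate}
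Both statements remain true if $M$ is increased in the definitions of $\MM^\ell$ and $\rho_P$.
\end{lemma}

\begin{proof}
The operator $\MM^\ell$ is dominated by the Hardy--Littlewood maximal operator. For (1), we may assume that $\varphi$ is supported in one cube $I$. The integral over $(3I)^c$ is $O(\Vert\varphi\Vert_1)$. On $3I$, integrate the weak $(1,1)$ inequality over the levels between $\eta\sup|\varphi|$ and $C\sup|\varphi|$. For (2), apply the weak $(1,1)$ inequality to $\varphi\chi_{3AP}$. The maximal function of the remainder is $O(\int|\varphi|\rho_P)$ on $AP$.
\end{proof}

\subsection{Dyadic trees}
For a dyadic cube $Q$ we write $\ell(Q)=2^{k(Q)}$. A \emph{tree} is a finite family of dyadic cubes with a largest member, its top, which contains every dyadic cube lying between a member and the top. We write $Q\sim Q'$ if $|k(Q)-k(Q')|\le1$ and $3Q\cap3Q'\ne\emptyset$.

\begin{lemma}\label{tentlemma}
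Let $R$ be a dyadic cube.
\begin{enumerate}
\item If $\TT$ is a tree with top $R$, then $\sum|Q|\lesssim|R|$, where the sum is over the pairs $Q\sim Q'$ with $Q\in\TT$ and $Q'\notin\TT$.
\item If numbers $m_Q\ge0$, $Q\subset R$, do not decrease as $Q$ shrinks, then
$$\sum_{Q,Q'\subset R,\ Q\sim Q'}|Q|\,|m_Q-m_{Q'}|\lesssim\int_R\sup_{Q\ni x}m_Q\,dx.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that exactly one member of a pair $Q\sim Q'$ is contained in a dyadic cube $S$. Then $\ell(Q)\lesssim\ell(S)$, and $Q$ lies within $C\ell(Q)$ of $\partial S$. Such pairs therefore have total volume $O(|S|)$. For (1), apply this to $R$ and to the maximal subcubes of $R$ outside $\TT$. For (2), apply it to the maximal cubes with $m_Q>\lambda$ and integrate in $\lambda$.
\end{proof}

\subsection{Triangular forms}
Let $\gamma_t(x):=(2\pi t)^{-n/2}e^{-|x|^2/2t}$, so that $2\partial_t\gamma_t=\Delta\gamma_t$. Fix $l\in\{1,\dots,n\}$. For $t>0$ and $c=(c_1,c_2,c_3)\in(\bbrn)^3$, define
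\begin{align*}
\Lambda(t,c):=t^{3/2}\iiint&F_1(x_1,z)F_2(x_2,z)H(x_1,x_2)\mu(z)\\
&\times\partial_1\gamma_t(x_1-c_1)\,\partial_l\gamma_t(x_2-c_2)\,\partial_l\gamma_t(z-c_3)\,dx_1dx_2dz.
\end{align*}
We use the volume-preserving coordinates $(u,v,e)$ given by
$$c_1=u-B_1v,\qquad c_2=u-B_2v-e,\qquad c_3=v.$$
Note that $e=c_1-c_2+c_3$.

A \emph{cell} is a dyadic cube $Q=P\times K$ in the space of $(u,v)$. We write $v_K$ for the center of $K$. Choose smooth nonnegative functions $\vartheta$ and $\vartheta'$, compactly supported in $(1/4,4)$ and $(-1,1)^n$, with $\sum_k\vartheta(4^{-k}t)=1$ and $\sum_{m\in\mathbb{Z}^n}\vartheta'(x-m)=1$. With $\ell=\ell(Q)$, put
$$\vartheta_P(t,u):=\vartheta(t/\ell^2)\,\vartheta'\big((u-u_P)/\ell\big),\qquad\vartheta_Q(t,u,v):=\vartheta_P(t,u)\,\vartheta'\big((v-v_K)/\ell\big).$$
The functions $\vartheta_Q$ sum to $1$, and two of them overlap only if $Q\sim Q'$. The windows of $Q$ are
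$$\rho_{i,Q}(x):=\rho_P(x+B_iv_K)\quad(i=1,2),\qquad\rho_{3,Q}(z)=\rho_{3,K}(z):=\ell^{-n}\big(1+|z-v_K|/\ell\big)^{-15M}.$$
They are comparable for $Q\sim Q'$. Suppressing $H$ from the notation, we set
$$\fA_Q(F_1,F_2;\mu):=\int\vartheta_Q\,\gamma_t(e)\,|\Lambda(t,c)|\,du\,dv\,de\,\frac{dt}t.$$

Bounded functions $f_1,f_2,h$ on $\bbrn$ are lifted to
\begin{equation}\label{lift}
F_i(x,z)=f_i(x+B_iz),\qquad H(x_1,x_2)=h(B_1x_2-B_2x_1),\qquad\mu=1.
\end{equation}
Since $B_1$ and $B_2$ commute, these functions are invariant under
\begin{equation}\label{symmetry}
(x_1,x_2,z)\mapsto(x_1-B_1s,\,x_2-B_2s,\,z+s),\qquad s\in\bbrn.
\end{equation}
Thus $\Lambda$ does not depend on $v$ in this case, and we define
$$\fA_P(f_1,f_2,h):=\int\vartheta_P\,\gamma_t(e)\,|\Lambda(t,c)|\,du\,de\,\frac{dt}t.$$
If $x=B_1x_2-B_2x_1$ and $\tau=x_1-x_2+z$, then $x_i+B_iz=x+B_i\tau$. Changing variables and convolving four Gaussians, we find for compactly supported $f_1,f_2$ that
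\begin{equation}\label{represent}
\int\gamma_t(e)\Lambda\,du\,de=-t^{3/2}\iint f_1(x+B_1\tau)f_2(x+B_2\tau)h(x)\,\partial_1\partial_l^2\gamma_{4t}(\tau)\,d\tau\,dx.
\end{equation}
Taking absolute values inside the integrals instead gives, with $\ell=\ell(P)$,
$$\fA_P(f_1,f_2,h)\lesssim\ell^{-n}\iint\big|f_1(x_1)f_2(x_2)h(B_1x_2-B_2x_1)\big|\,e^{-c(|x_1-u_P|^2+|x_2-u_P|^2)/\ell^2}dx_1dx_2.$$
Here $|B_1x_2-B_2x_1-u_P|\lesssim|x_1-u_P|+|x_2-u_P|$. Now let $\TT$ be a tree with top $P_0$, and suppose that $|h|\le1$ and $\int|f_i|\rho_P\le1$ for $P\in\TT$. If one of $f_1,f_2,h$ vanishes on $AP_0$ with $A\ge3$, summing the last estimate yields
\begin{equation}\label{tail}
\sum_{P\in\TT}\fA_P(f_1,f_2,h)\lesssim e^{-cA^2}|P_0|.
\end{equation}

\section{Proof of Theorem \ref{mainthm}}\label{sec:main}

The theorem follows from the local estimate below.

\begin{proposition}\label{local}
Let $\epsilon>0$ and $N\ge2$, and let $\TT$ be a tree in $\bbrn$ with top $P_0$. Suppose that $|h|\le1$, $0\le f_i\le N$, and $\int f_i\rho_P\le1$ for $i=1,2$ and all $P\in\TT$. Then
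$$\sum_{P\in\TT}\fA_P(f_1,f_2,h)\lesssim_\epsilon N^\epsilon|P_0|.$$
\end{proposition}

We prove Proposition \ref{local} in Section \ref{sec:local}. Assuming it, we show that for $r>1$, $0<p<1$, and $\omega\in RH_{1/(1-p)}$,
\begin{equation}\label{CF}
\big\Vert T_\fm(f_1,f_2)\big\Vert_{L^p(\omega)}\lesssim\Vert\fm\Vert\,\big\Vert\mathbf{M}_r(f_1,f_2)\big\Vert_{L^p(\omega)},
\end{equation}
where $\mathbf{M}_r(f_1,f_2)(x):=\sup_{Q\ni x}\prod_{i=1}^2\big(|Q|^{-1}\int_Q|f_i|^r\big)^{1/r}$. This suffices. Indeed, if $\www\in A_{\ppp}$, then $\www\in A_{\ppp/r}$ for some $1<r<\min\{p_1,p_2\}$, and so $\mathbf{M}_r$ maps $L^{p_1}(w_1)\times L^{p_2}(w_2)$ to $L^p(v_{\www})$; both facts are proved in \cite{LOPTT}. Normalize $\Vert\fm\Vert=1$ and write $\langle f\rangle_P:=(\int|f|^r\rho_P)^{1/r}$.

\medskip

\noindent{\bf Step 1.} We claim that if $|h|\le1$ and $\langle f_i\rangle_P\le1$ for all $P$ in a tree $\TT$ with top $P_0$, then
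\begin{equation}\label{rtree}
\sum_{P\in\TT}\fA_P(f_1,f_2,h)\lesssim_r|P_0|.
\end{equation}
We may assume $f_i\ge0$. Let $f_i^0$ be the part of $f_i$ where $f_i\le1$, and for $\nu\ge1$ let $f_i^\nu$ be the part where $2^{\nu-1}<f_i\le2^\nu$. Then $\int f_i^\nu\rho_P\lesssim2^{-\nu(r-1)}$ for $P\in\TT$. After rescaling, Proposition \ref{local} bounds the contribution of $(f_1^{\nu_1},f_2^{\nu_2})$ by
$$C\,2^{-(\nu_1+\nu_2)(r-1)}\,2^{\epsilon r\max\{\nu_1,\nu_2\}}|P_0|.$$
This is summable if $\epsilon r<r-1$.

\medskip

\noindent{\bf Step 2.} Taking Fourier transforms shows that $\int_0^\infty t^{3/2}\partial_1\Delta\gamma_{4t}(\tau)\,dt/t$ is a nonzero multiple of $\tau_1/|\tau|^{n+1}$. With a suitable constant $c_n$, define $T_P\in L^1(\bbrn)$ by
$$\int T_P\,h:=c_n\sum_{l=1}^n\iint\vartheta_P\,\gamma_t(e)\,\Lambda\,du\,de\,\frac{dt}t\,d\fm(B),$$
where $\Lambda$ is formed from \eqref{lift}. By \eqref{represent}, the sum of $T_P$ over $|k(P)|\le k$ is obtained from $T_\fm(f_1,f_2)$ by replacing the kernel with an odd kernel of size $O(|\tau|^{-n})$. These kernels converge pointwise to the Riesz kernel as $k\to\infty$. Moreover, $f_1(x+B_1\tau)f_2(x+B_2\tau)$ is smooth and compactly supported in $\tau$, uniformly in $B$, because $B_1-B_2=I$. The sums therefore converge pointwise to $T_\fm(f_1,f_2)$. By Fatou's lemma it is enough to estimate them for fixed $k$.

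Declare all dyadic cubes of side $2^k$ to be tops. Given a top $P_0$, the next tops are the maximal $P\subset P_0$ with $\langle f_i\rangle_P>C\langle f_i\rangle_{P_0}$ for some $i$. By Lemma \ref{maxlemma}(2), they cover at most half of $P_0$ if $C$ is large. This partitions the cubes with $|k(P)|\le k$ into trees $\TT(P_0)$ that do not depend on $B$. The tops contain pairwise disjoint sets $E(P_0)$ with $|E(P_0)|\ge|P_0|/2$.

Let $S_{P_0}:=\sum_{P\in\TT(P_0)}T_P$. By \eqref{rtree}, \eqref{tail}, and duality,
$$\int_{2^{j+1}P_0\setminus2^jP_0}|S_{P_0}|\lesssim e^{-c4^j}|P_0|\langle f_1\rangle_{P_0}\langle f_2\rangle_{P_0},\qquad j\ge0,$$
and the integral over $P_0$ obeys the bound for $j=0$. The weight $\omega$ lies in $A_\infty$ and is doubling. H\"older's inequality on each annulus and the reverse H\"older inequality thus give
$$\int|S_{P_0}|^p\omega\lesssim\big(\langle f_1\rangle_{P_0}\langle f_2\rangle_{P_0}\big)^p\,\omega\big(E(P_0)\big).$$
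Since $M>2n$, we have $\langle f_1\rangle_{P_0}\langle f_2\rangle_{P_0}\lesssim\inf_{P_0}\mathbf{M}_r(f_1,f_2)$. Summing over the tops with the $p$-triangle inequality proves \eqref{CF}. \qed

\begin{proof}[Proof of Corollary \ref{maincor}]
A change of variables gives $H_\theta=\pm T_B$ with $B=\theta_2/(\theta_1-\theta_2)$. Hence, for every finite measure $\fm$ on $\Sigma_\delta$, the operator $H_\fm:=\int H_\theta\,d\fm(\theta)$ has norm $O_\delta(\Vert\fm\Vert)$. For $p<1$ this is Theorem \ref{mainthm}, for $p>1$ it follows from Theorem \ref{thmB}, and for $p=1$ it follows by bilinear interpolation. This proves (1), and by \eqref{rotation} it proves (2) for odd $\Omega$.

For even $\Omega\in L\log L$ we use the bounded variation of the symbol, as in \cite{DX}. On the unit circle the symbol of $\LL_\Omega$ is $m(\xi)=-\int\Omega(\theta)\log|\xi\cdot\theta|\,d\theta$. Its angular derivative is a multiple of the rotated conjugate function of $\Omega$, which is integrable by Zygmund's theorem. Also, $m$ is smooth near the line $\xi_1+\xi_2=0$. Let $\beta$ be a smooth even cutoff, homogeneous of degree zero, which equals $1$ near this line and is supported where $m$ is smooth. Then $\beta m$ is a Coifman--Meyer symbol, so its operator is bounded for all our exponents \cite{GT}.

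The symbol $\sgn(\xi_1)(1-\beta)m$ is odd, has bounded variation on the circle, and vanishes near that line. It therefore equals $\int\sgn(\xi\cdot\theta)\,d\fm(\theta)$ almost everywhere, where $\fm$ is a multiple of its rotated derivative and is supported in some $\Sigma_{\delta'}$. The remaining part of $\LL_\Omega(f_1,f_2)$ is thus a multiple of $H_\fm(g,f_2)$, where $g$ is the Hilbert transform of $f_1$. The bound for $H_\fm$ applies to the smooth decaying function $g$ by truncation and Fatou's lemma, and $\Vert g\Vert_{p_1}\lesssim\Vert f_1\Vert_{p_1}$.
\end{proof}

\section{Proof of Proposition \ref{local}}\label{sec:local}

We call $\phi(x,z)\ge0$ \emph{$(D,\eta)$-regular at scale $\ell$} if, for all dyadic cubes $I,K\subset\bbrn$ of side $\ell$ and all $0\le a\le\chi_I$, $0\le b\le\chi_K$,
\begin{equation}\label{regular}
\ell^{-2n}\iint\phi(x,z)a(x)b(z)\,dx\,dz\le D\,\bar a\,\bar b+\eta,\qquad\bar a:=\ell^{-n}\!\int a,\quad\bar b:=\ell^{-n}\!\int b.
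\end{equation}
The next proposition, proved in Section \ref{sec:regular}, estimates weighted triangular forms with regular kernels.

\begin{proposition}\label{regprop}
Let $\ell_*=2^{k_*}$, $N,\Pi\ge2$, and $0<\eta\le(N\Pi)^{-4}$. Let $H$ be real with $|H|\le1$. Assume the following.
\begin{itemize}
\item[(A1)] The functions $\mu_1,\mu_2,\mu_3$ are positive and integrable, and
$$\mu_i(x)\le\Pi\,(1+|x-x'|/\ell_*)^{2n+2}\mu_i(x')\qquad\text{for all }x,x'.$$
\item[(A2)] For $i=1,2$ and $k\le k_*$, we have $0\le\phi_{i,k}\le\bar\phi_{i,k}\le N$ and $\bar\phi_{i,k-1}\le\bar\phi_{i,k}$, and $\bar\phi_{i,k}$ is $(1,\eta)$-regular at scale $2^k$.
\item[(A3)] The family $\TT$ is a finite union of trees in $\bbrn$ with tops of side $\ell_*$, and $E$ is a set with $|P\cap E|\ge|P|/2$ for all $P\in\TT$.
\end{itemize}
Choose points $u_P^*\in P\cap E$. For $k<k_*$ let $\Delta_{i,k}:=|\phi_{i,k+1}-\phi_{i,k}|$, let $\Delta^\sharp_{i,k}$ satisfy $\Delta^\sharp_{i,k}(x,z)\ge\Delta_{i,k}(x,z')$ whenever $|z-z'|_\infty\le2^k$, and put
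$$\Delta^*_{i,k}:=\Delta_{i,k}+N\Pi^4\eta^{2/3}\Delta^\sharp_{i,k}.$$
Then, with $F_{i,k}(x,z):=\mu_i(x)\phi_{i,k}(x,z)$,
$$\sum_{Q=P\times K,\ P\in\TT}\fA_Q\big(F_{1,k(Q)},F_{2,k(Q)};\mu_3\big)\lesssim\big(\log(1/\eta)\big)^C(\II_0+\II_1+\II_2),$$
where
\begin{align*}
\II_0&:=\int_E\int\MM^{\ell_*}\mu_1(u-B_1v)\,\MM^{\ell_*}\mu_2(u-B_2v)\,\mu_3(v)\,dv\,du,\\
\II_1&:=\sum_{\substack{P\in\TT\\ k(P)<k_*}}|P|\iint\Delta^*_{1,k(P)}(x,z)\,\rho_P(x+B_1z)\,\mu_1(x)\mu_3(z)\,\MM^{\ell_*}\mu_2(u_P^*-B_2z)\,dx\,dz,
\end{align*}
and $\II_2$ is obtained from $\II_1$ by interchanging the indices $1$ and $2$.
\end{proposition}

We turn to Proposition \ref{local}. In this section constants may also depend on $\epsilon$. We may assume that $h$ is real and $N$ is large. By \eqref{tail}, we may also assume that $f_1,f_2$ are supported in $3P_0$, so that $\Vert f_i\Vert_1\lesssim|P_0|$. Put
$$L:=\log N,\qquad\Theta:=N^{\epsilon/3},\qquad m_0:=\lceil3/\epsilon\rceil,\qquad\eta_j:=N^{-1000^j}\quad(1\le j\le2m_0).$$

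\noindent{\bf Step 1. Removal of dense pieces.}
For each $i=1,2$, $1\le j\le2m_0$, and $1\le m\le m_0$, we run a separate procedure, called procedure $(j,m)$ for $f_i$. Start with $X=3P_0$ and take the scales $\ell=\ell(P_0),\ell(P_0)/2,\dots$ in turn. As long as $(f_i\chi_X)(x+B_iz)$ is not $(C_0L\Theta^m,\eta_j)$-regular at the current scale, remove a set from $X$ as follows.

Let $a,b,I,K$ violate \eqref{regular}, and put
$$\psi^0(x):=\ell^{-n}\int a(x-B_iz)b(z)\,dz.$$
Then $\ell^{-n}\int_Xf_i\psi^0>C_0L\Theta^m\bar a\bar b+\eta_j$, and in particular $\bar a\bar b\ge\eta_j/N$. The function $\psi^0$ is at most $\bar b$ and is supported in a set of measure $O(\ell^n)$. The set where $\psi^0\le c\eta_j/N$ therefore contributes at most $\eta_j$, and only $O(L)$ dyadic levels remain. If $C_0$ is large, there is $\lambda<\bar b$ such that $S:=X\cap\{\psi^0>\lambda\}$ satisfies
\begin{equation}\label{mass}
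\int_Sf_i\ge\Theta^m\,\bar a\bar b\,\ell^n/\lambda.
\end{equation}
Remove $S$ from $X$. The mass removed is at least $\ell^n\eta_j/N$, so each scale is finished after finitely many removals. Nothing is removed when $m=m_0$, since $\Theta^{m_0}\ge N$.

We index the removed sets by $\alpha$ and write $S_\alpha=S$, $\ell_\alpha=\ell$, and $D_\alpha=\Theta^m$. Let $\zeta_I(x):=(1+|x-u_I|/\ell)^{-n-1}$, define $\zeta_K$ likewise, and let $c':=1+\ell^{-n}\int\zeta_I$. Set
$$a_\alpha:=\frac{c'\bar b}{\lambda}(a+\bar a\zeta_I),\qquad b_\alpha:=\frac{b+\bar b\zeta_K}{c'\bar b\,\ell^n},\qquad\psi_\alpha(x):=\int a_\alpha(x-B_iz)b_\alpha(z)\,dz.$$
Then
\begin{gather}
\int b_\alpha=1,\qquad\psi_\alpha\ge1\ \text{ on }S_\alpha,\qquad D_\alpha\int a_\alpha\lesssim\int_{S_\alpha}f_i,\label{piece1}\\
\frac{a_\alpha(x)}{a_\alpha(x')}+\frac{b_\alpha(x)}{b_\alpha(x')}\lesssim\frac N{\eta_j}\big(1+|x-x'|/\ell_\alpha\big)^{n+1}.\label{piece2}
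\end{gather}
The set
$$S_\alpha^+:=\Big\{x:\ell^{-n}\int_{3K}a(x-B_iz)\,dz>\lambda\Big\}$$
contains $S_\alpha+B_i[-\ell,\ell]^n$, and $|S_\alpha^+|\lesssim\ell^n\min\{1,\bar a/\lambda\}$. By \eqref{mass} and $\lambda<\bar b$, we get $\int_{S_\alpha}f_i\gtrsim\max\{\bar a,\bar b\}|S^+_\alpha|$. Hence
\begin{equation}\label{piece3}
|S_\alpha^+|\lesssim(N/\eta_j)^{1/2}\int_{S_\alpha}f_i.
\end{equation}

For each $i$ we add a trivial piece with $S_\alpha=3P_0$, $\ell_\alpha=\ell(P_0)$, and $D_\alpha=1$. Here $a_\alpha=C\zeta_{P_0}$, and $b_\alpha$ is the multiple of $\zeta_{[0,\ell_\alpha)^n}$ with integral $1$. This piece satisfies \eqref{piece2}, and it satisfies \eqref{piece1} with $|P_0|$ in place of $\int_{S_\alpha}f_i$.

\medskip

\noindent{\bf Step 2. The exceptional set.}
For a piece $\alpha$ of $f_i$, define
$$W_\alpha(u):=D_\alpha\int\MM^{\ell_\alpha}a_\alpha(u-B_iz)\,b_\alpha(z)\,dz.$$
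Lemma \ref{maxlemma}(1) and \eqref{piece2} give $\Vert W_\alpha\Vert_1\lesssim LD_\alpha\Vert a_\alpha\Vert_1$. Let $W$ be the sum of the $W_\alpha$ over all pieces of both functions. The sets removed by any one procedure are disjoint, so $\Vert W\Vert_1\lesssim L|P_0|$ by \eqref{piece1}. For large $C_1$, the set
$$E:=\{u\in P_0:W(u)\le C_1L\}$$
therefore satisfies $|P_0\setminus E|\le|P_0|/4$.

The maximal dyadic cubes $P\subset P_0$ with $|P\cap E|<|P|/2$ cover at most half of $P_0$. Let $\TT'$ consist of the cubes of $\TT$ contained in none of them. We will prove that
\begin{equation}\label{goal}
\sum_{P\in\TT'}\fA_P(f_1,f_2,h)\lesssim L^C\Theta^2|P_0|.
\end{equation}
Since $L^C\Theta^2\lesssim N^\epsilon$, repeating the whole argument on the trees below those maximal cubes then proves the proposition.

\medskip

\noindent{\bf Step 3. A common accuracy for both functions.}
Let $m_{i,j}(x,k)$ be the largest $m$ such that $x$ has been removed, at a scale at least $2^k$, by some procedure $(j',m)$ for $f_i$ with $j'\le j$. Set $m_{i,j}(x,k)=0$ if there is no such $m$. This number is less than $m_0$, and it does not decrease when $j$ increases or $k$ decreases.

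Given $x_1,x_2$, and $k$, there is therefore a least $j<2m_0$ such that
$$m_{i,j+1}(x_i,k)=m_{i,j}(x_i,k)\qquad\text{for both }i=1,2.$$
Classify $(x_1,x_2)$ by this $j$ and by the two sequences $\pi_i=(m_{i,1},\dots,m_{i,j+1})(x_i,k)$. There are $O(1)$ classes, and each is a product set. It suffices to fix one class and to prove \eqref{goal} with $f_i$ replaced by $f_{i,k(P)}$, where $f_{i,k}$ is the restriction of $f_i$ to the points whose sequence at scale $2^k$ is $\pi_i$.

Let $m_i$ be the last entry of $\pi_i$, and put $A_i:=C_0L\Theta^{m_i+1}$ and $\eta:=\eta_{j+1}$. The following properties are immediate from the definitions.
\begin{itemize}
\item[(C1)] We have $f_{i,k}\le g_{i,k}$, where $g_{i,k}$ is the restriction of $f_i$ to the set left by procedure $(j+1,m_i+1)$ after the scale $2^k$. The function $g_{i,k}(x+B_iz)$ is $(A_i,\eta)$-regular at scale $2^k$.
\item[(C2)] We have $f_{i,k}=\sum_{\ell_\alpha\ge2^k}f_{i,k}\chi_{S_\alpha}$. Here $\alpha$ runs through the pieces of procedure $(j',m_i)$, where $j'\le j$ is the first index at which $\pi_i$ takes the value $m_i$. If $m_i=0$, we use the trivial piece. In either case $D_\alpha=\Theta^{m_i}$.
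\item[(C3)] We have $\sum_k|f_{i,k+1}-f_{i,k}|\le2f_i$. The function $f_{i,k+1}-f_{i,k}$ is supported in the union of the sets removed at scale $2^k$ by procedures for $f_i$ with first index at most $j+1$.
\end{itemize}
Let $Z_{i,k}$ be the union of the enlarged sets $S^+$ corresponding to the sets in (C3). By \eqref{piece3},
\begin{equation}\label{touched}
\sum_k|Z_{i,k}|\lesssim(N/\eta)^{1/2}|P_0|.
\end{equation}

\noindent{\bf Step 4. Summation over the pieces.}
Fix a piece $\alpha$ of $f_1$ and a piece $\beta$ of $f_2$ as in (C2), and let $\ell_*:=\min\{\ell_\alpha,\ell_\beta\}$. Define
$$\phi_{1,k}(x,z):=\frac{f_{1,k}\chi_{S_\alpha}}{A_1\psi_\alpha}(x+B_1z),\qquad\phi_{2,k}(x,z):=\frac{f_{2,k}\chi_{S_\beta}}{A_2\psi_\beta}(x+B_2z).$$
For $\sigma\in\bbrn$, set
$$\mu_1(x):=a_\alpha(x),\qquad\mu_2(x):=a_\beta(x-B_2\sigma),\qquad\mu_3(z):=b_\alpha(z)b_\beta(z+\sigma).$$
Insert the identity
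$$\psi_\alpha(x+B_1z)=\int a_\alpha(x-B_1s)b_\alpha(z+s)\,ds$$
and its analogue for $\beta$, with variable $s+\sigma$, into the lifted form. The symmetry \eqref{symmetry} turns the integration in $s$ into an integration in $v$. Thus, for $k=k(P)$ with $2^k\le\ell_*$ and $H$ as in \eqref{lift},
$$\fA_P\big(f_{1,k}\chi_{S_\alpha},f_{2,k}\chi_{S_\beta},h\big)\le A_1A_2\int\sum_K\fA_{P\times K}\big(\mu_1\phi_{1,k},\mu_2\phi_{2,k};\mu_3\big)\,d\sigma.$$

For each $\sigma$, apply Proposition \ref{regprop} to the cubes of $\TT'$ of side at most $\ell_*$, with
$$\Pi=(N/\eta_j)^3,\qquad\bar\phi_{i,k}=A_i^{-1}g_{i,k}(x+B_iz),\qquad\Delta^\sharp_{i,k}=A_i^{-1}N\chi_{Z_{i,k}}(x+B_iz).$$
The hypotheses follow from \eqref{piece1}, \eqref{piece2}, (C1), and (C3). Note also that $\log(1/\eta)\lesssim L$ and $N^3\Pi^6\eta^{1/6}\le1$.

After integration in $\sigma$, the first term factors:
$$A_1A_2\int\II_0\,d\sigma\lesssim L^2\Theta^2\int_EW_\alpha W_\beta.$$
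Its sum over $\alpha,\beta$ is $O(L^4\Theta^2|P_0|)$ by the definition of $E$. In the same way, with $k=k(P)$,
$$A_1A_2\int\II_1\,d\sigma\lesssim L\Theta\sum_P|P|\,W_\beta(u_P^*)\int\Big(|f_{1,k+1}-f_{1,k}|\chi_{S_\alpha}+N^2\Pi^4\eta^{2/3}\chi_{Z_{1,k}}\psi_\alpha\Big)\rho_P.$$
We have $\sum_\beta W_\beta(u_P^*)\lesssim L$. By \eqref{piece2}, we also have
$$\sum_{\ell_\alpha\ge\ell(P)}\psi_\alpha(x)\lesssim\Pi^2\Big(1+\frac{|x-u_P|}{\ell(P)}\Big)^{n+1}W(u_P^*)\lesssim L\Pi^2\Big(1+\frac{|x-u_P|}{\ell(P)}\Big)^{n+1}.$$
Now sum over $\alpha$ and $\beta$, then over the cubes $P$ of a fixed size, and finally over $k$. By (C3) and \eqref{touched}, the total is at most a constant times
$$L^3\Theta\Big(\Vert f_1\Vert_1+N^2\Pi^6\eta^{2/3}(N/\eta)^{1/2}|P_0|\Big)\lesssim L^3\Theta|P_0|.$$
The term $\II_2$ is treated identically after the substitution $(x,z)\mapsto(x+B_2\sigma,z-\sigma)$. This proves \eqref{goal}. \qed

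\section{Proof of Proposition \ref{regprop}}\label{sec:regular}

We use the following energy estimate, proved in Section \ref{sec:energy}. It allows the kernels and the weights of their rows to change from cell to cell. We adopt the convention $0/0=0$.

\begin{proposition}\label{energy}
Let $\mu\ge0$ be integrable, let $H$ be real with $|H|\le1$, and let $L\ge1$ and $0<\eta_0\le1/2$. Put
$$\Vert\varphi\Vert_Q:=\Vert\varphi\Vert_{L^1(\mu\rho_{3,Q})}+\eta_0\Vert\varphi\Vert_{L^3(\mu\rho_{3,Q})}.$$
For each $Q$ in a finite family $\QQ$ of cells and $i=1,2$, let $U_{i,Q}(x)\ge0$ be integrable and let $0\le F_{i,Q}(x,z)\le C_QU_{i,Q}(x)$ for some $C_Q<\infty$. Set $U_{i,Q}=0$ and $F_{i,Q}=0$ for $Q\notin\QQ$. Suppose that for all $Q\in\QQ$:
\begin{itemize}
\item[(B1)] $\int\mu\rho_{3,Q}\le L$ and $\int U_{i,Q}\,\rho_{i,Q}\le L$;
\item[(B2)] $\Vert F_{i,Q}(x,\cdot)\Vert_Q\le L\,U_{i,Q}(x)$ for all $x$;
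\item[(B3)] for all $\varphi\ge0$,
$$\int\Big(\int F_{i,Q}(x,z)\varphi(z)\mu(z)\rho_{3,Q}(z)\,dz\Big)^2\frac{\rho_{i,Q}(x)}{U_{i,Q}(x)}\,dx\le L^2\Vert\varphi\Vert_Q^2.$$
\end{itemize}
Then
$$\sum_{Q\in\QQ}\fA_Q(F_{1,Q},F_{2,Q};\mu)\lesssim L^C\log(1/\eta_0)\sum_{Q\sim Q'}|Q|\,d(Q,Q'),$$
where
$$d(Q,Q'):=\sum_{i=1}^2\int\Big(|U_{i,Q}-U_{i,Q'}|(x)+\big\Vert(F_{i,Q}-F_{i,Q'})(x,\cdot)\big\Vert_Q\Big)\rho_{i,Q}(x)\,dx.$$
\end{proposition}

In the rest of this section, $L:=\log(1/\eta)$ and $\eta_0:=N\Pi^2\eta^{2/3}$. Note that $N\eta_0\le1$.

\medskip

\noindent{\bf Step 1. Row weights and stopping cells.}
Fix a cell $R=P_R\times K_R$ with $P_R\in\TT$. For $i=1,2,3$, put
$$\xi_i=\xi_i(R):=\int\mu_i\,\rho_{i,R},\qquad\tilde\mu_i:=\mu_i/\xi_i.$$
By (A1),
\begin{equation}\label{tempered}
\tilde\mu_3(z)+\tilde\mu_3(z)^{-1}\lesssim\Pi\,\big(1+|z-v_{K_R}|/\ell(R)\big)^{2n+2}.
\end{equation}
For a cell $Q\subset R$, let $\nu_i$ be the measure with density $\tilde\mu_i\rho_{i,Q}$ and let $|\nu_i|$ be its mass. This density varies by a factor $O(\Pi)$ on each dyadic cube of side $\ell(Q)$. Summing \eqref{regular} over pairs of such cubes gives, for $i=1,2$ and bounded $a,b\ge0$,
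\begin{equation}\label{measreg}
\iint\bar\phi_{i,k(Q)}\,ab\,d\nu_id\nu_3\le\int a\,d\nu_i\int b\,d\nu_3+C\Pi^2\eta\,|\nu_i||\nu_3|\,\Vert a\Vert_\infty\Vert b\Vert_\infty.
\end{equation}

For dyadic $K\subset K_R$, define the running maximum of the row sums by
$$m_{i,K}(x):=1+\max_{K\subset K'\subset K_R}\int\bar\phi_{i,k(R)}(x,z)\,\tilde\mu_3(z)\rho_{3,K'}(z)\,dz.$$
Let $m_i(x,v):=\sup_{K\ni v}m_{i,K}(x)$; this function is bounded by \eqref{tempered}. Split the $z$-integral at $3K_R$. Outside $3K_R$ we have $\rho_{3,K'}\lesssim\rho_{3,R}$. Inside, apply Lemma \ref{maxlemma}(1), using \eqref{tempered} and $\eta N\Pi\le1$. This gives
$$\frac1{|K_R|}\int_{K_R}m_i(x,v)\,dv\lesssim L\Big(1+\int\bar\phi_{i,k(R)}(x,z)\,\tilde\mu_3(z)\rho_{3,R}(z)\,dz\Big).$$
Hence, by \eqref{measreg} with $Q=R$,
\begin{equation}\label{rowavg}
\frac1{|K_R|}\int_{K_R}\int m_i(x,v)\,\tilde\mu_i(x)\rho_{i,R}(x)\,dx\,dv\lesssim L.
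\end{equation}

For $Q=P\times K\subset R$, put $U_{i,Q}:=\tilde\mu_i\,m_{i,K}$. The \emph{stopping cells} of $R$ are the maximal $Q\subset R$ for which
$$\int\tilde\mu_3\rho_{3,Q}>C_1\qquad\text{or}\qquad\int U_{i,Q}\,\rho_{i,Q}>C_1L\quad\text{for some }i\in\{1,2\}.$$
For $(u,v)\in Q$, the last integral is at most $C\MM^{\ell(R)}\big(\tilde\mu_im_i(\cdot,v)\big)(u-B_iv)$. Apply Lemma \ref{maxlemma}(2) in $u$ for each fixed $v$, and then use \eqref{rowavg}. For the first condition, apply the same lemma in $v$. If $C_1$ is large, it follows that the stopping cells cover at most half of $R$.

Let $\QQ_R$ be the tree of cells $P\times K\subset R$ with $P\in\TT$ that are contained in no stopping cell. Start from all cells $P\times K$ with $P\in\TT$ of side $\ell_*$, and iterate on the stopping cells whose first factor lies in $\TT$. This partitions the cells in the proposition into trees $\QQ_R$. Their tops $R$ contain pairwise disjoint sets of measure at least $|R|/2$.

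\medskip

\noindent{\bf Step 2. The estimate on one tree.}
We apply Proposition \ref{energy} to $\QQ_R$, with $\mu=\tilde\mu_3$, $F_{i,Q}=\tilde\mu_i\phi_{i,k(Q)}$, and $CL$ in place of $L$. Condition (B1) is the stopping rule. Condition (B2) holds because $\phi_{i,k(Q)}\le\bar\phi_{i,k(R)}$ and $N\eta_0\le1$.

For (B3), let $\mathsf{T}\varphi(x):=\int\bar\phi_{i,k(Q)}(x,z)\varphi(z)\,d\nu_3(z)$. Since $U_{i,Q}\ge\tilde\mu_i$, it suffices to show that
\begin{equation}\label{hyper}
\Vert\mathsf{T}\varphi\Vert_{L^2(\nu_i)}\lesssim L\Vert\varphi\Vert_Q.
\end{equation}
Here $|\nu_i|\lesssim L$ and $|\nu_3|\lesssim1$. Normalize $\Vert\varphi\Vert_{L^3(\nu_3)}=1$. Let $\varphi'$ be the part of $\varphi$ where $\varphi\le\eta^{-1/3}$, and let $\varphi''$ be the rest. Then $\Vert\varphi''\Vert_1\le\eta^{2/3}$, so $\mathsf{T}\varphi''\le\eta_0$ pointwise. The function $a:=\mathsf{T}\varphi'$ is at most $N\Vert\varphi\Vert_1$. Applying \eqref{measreg} to $(a,\varphi')$ and then to $(1,\varphi')$, we obtain
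$$\Vert a\Vert_2^2\le\Vert a\Vert_1\Vert\varphi\Vert_1+CL\eta_0\Vert\varphi\Vert_1\lesssim L\Vert\varphi\Vert_1^2+L\eta_0\Vert\varphi\Vert_1.$$
This proves \eqref{hyper}.

Next we estimate $\sum|Q|\,d(Q,Q')$. If only one of the two cells lies in $\QQ_R$, then $d(Q,Q')\lesssim L^2$. By Lemma \ref{tentlemma}(1), these pairs contribute $O(L^2|R|)$. For pairs inside $\QQ_R$, note that for fixed $K$,
$$\sum_{P\subset P_R,\ \ell(P)=\ell(K)}|P|\,\rho_{i,P\times K}\lesssim|P_R|\,\rho_{i,R}.$$
The changes of $U_{i,Q}$ therefore contribute at most a constant times
$$|P_R|\int\sum_{K\sim K'}|K|\,\big|m_{i,K}(x)-m_{i,K'}(x)\big|\,\tilde\mu_i(x)\rho_{i,R}(x)\,dx\lesssim L|R|,$$
by Lemma \ref{tentlemma}(2) and \eqref{rowavg}. The kernels change only between different scales, and we charge each such change to the smaller cell. Undoing the normalization, we conclude that the contribution of $\QQ_R$ is at most $CL^C$ times
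\begin{equation}\label{onetree}
\xi_1\xi_2\xi_3|R|+\sum_{i=1}^2\ \sum_{Q\in\QQ_R\setminus\{R\}}|Q|\,\xi_{3-i}\int\xi_3\big\Vert\Delta_{i,k(Q)}(x,\cdot)\big\Vert_Q\,\mu_i(x)\rho_{i,Q}(x)\,dx.
\end{equation}

\noindent{\bf Step 3. Summation over the trees.}
For $Q=P\times K\subset R$, $u\in P$, and $z\in\bbrn$, comparing centers gives
\begin{equation}\label{xibound}
\xi_i(R)\lesssim\big(1+|z-v_K|/\ell(Q)\big)^M\MM^{\ell_*}\mu_i(u-B_iz),\qquad i=1,2.
\end{equation}
Let $\Phi(u,v)$ be the integrand of $\II_0$, restricted to $u\in E\cap\bigcup_{P\in\TT}P$. Insert \eqref{xibound} with $Q=R$ into the integral defining $\xi_3$, and average over $u\in P_R\cap E$. With the maximal operator of $\bbr^{2n}$, we get
$$\xi_1\xi_2\xi_3\lesssim\inf_R\MM^{\ell_*}\Phi.$$
The functions $\MM^{\ell_*}\mu_i$ inherit (A1). By (A3), the supremum of $\Phi$ on a cell of side $\ell_*$ is thus at most $C\Pi^3$ times its average there. The disjoint sets from Step 1 and Lemma \ref{maxlemma}(1) now give
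$$\sum_R\xi_1\xi_2\xi_3|R|\lesssim\int\MM^{\ell_*}\Phi\lesssim L\int\Phi\le L\,\II_0.$$

It remains to treat the second term of \eqref{onetree}, say for $i=1$. Write $\ell=\ell(Q)$ and $k=k(Q)$. Split the $L^3$ norm over the dyadic cubes $K'$ of side $\ell$, and use
$$\sup_{z'\in K'}\Delta_{1,k}(x,z')\le\Delta^\sharp_{1,k}(x,z),\qquad z\in K'.$$
By \eqref{tempered} and the rapid decay of $\rho_{3,Q}$, we obtain
$$\xi_3\big\Vert\Delta_{1,k}(x,\cdot)\big\Vert_Q\lesssim\int\Delta^*_{1,k}(x,z)\,\mu_3(z)\,\ell^{-n}\big(1+|z-v_K|/\ell\big)^{-3M}dz.$$
Bound $\xi_2$ by \eqref{xibound} with $u=u_P^*$. The resulting expression no longer depends on $R$. Finally, for fixed $P$,
$$\sum_K\rho_{1,P\times K}(x)\big(1+|z-v_K|/\ell\big)^{-2M}\lesssim\rho_P(x+B_1z).$$
The sum of these terms over all trees is therefore $O(\II_1)$. The case $i=2$ gives $O(\II_2)$. \qed

\section{Proof of Proposition \ref{energy}}\label{sec:energy}

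All Hilbert spaces in this section are real. We write $X\lessapprox Y$ if
$$X\le C\big(L(1+|e|/\sqrt t)\big)^CY.$$
Let $s$ range over $\{1,\frac12,\frac14,\dots\}$, and put $\kappa=\kappa(s):=s\max\{s,\eta_0\}$. For a positive trace class operator $T$, define
$$\Psi(T):=\tr\big(T-\log(1+T)\big),\qquad y(T):=T(1+T)^{-1}.$$
The map $y$ is operator monotone, and the differential of $\Psi$ at $T$ is $T'\mapsto\tr(y(T)T')$.

\medskip

\noindent{\bf Step 1. The energies.}
Fix data $(F_1,F_2,U_1,U_2)$ and put $\phi_i:=F_i/U_i$. Given variances $t_1,t_2,t_3\in\{t,2t\}$, consider the measures
$$d\nu_i:=U_i(x)\gamma_{t_i}(x-c_i)\,dx\quad(i=1,2),\qquad d\nu_3:=\mu(z)\gamma_{t_3}(z-c_3)\,dz.$$
Let $\sF_i:L^2(\nu_3)\to L^2(\nu_i)$ and $\sH:L^2(\nu_2)\to L^2(\nu_1)$ be the Hilbert--Schmidt operators with kernels $\phi_i$ and $H$. On $L^2(\nu_1)$, $L^2(\nu_2)$, and $L^2(\nu_3)$, respectively, define
$$T_1:=\frac{\sF_1\sF_1^*}{s^2}+\frac{\sH\sH^*}{\kappa^2},\qquad T_2:=\frac{\sF_2\sF_2^*}{s^2}+\frac{\sH^*\sH}{\kappa^2},\qquad T_3:=\frac{\sF_1^*\sF_1}{s^2}+\frac{\sF_2^*\sF_2}{s^2}.$$
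Denote the two summands of $T_i$ by $T_i'$ and $T_i''$. The energy at the vertex $i$ is
$$\EE_i(t,c):=\Psi(T_i)+\Psi(T_i')+\Psi(T_i''),$$
computed with $t_i=t$ and with the other two variances equal to $2t$.

Suppose that $(t,u,v)$ lies in the support of $\vartheta_Q$ and that the data satisfy (B1)--(B3) at $Q$, with $CL$ in place of $L$. Then $\gamma_{t_i}(\cdot-c_i)\lessapprox\rho_{i,Q}$ for $i=1,2,3$. The three measures therefore have mass $\lessapprox1$, and
\begin{equation}\label{admissible}
\Vert\phi_i(x,\cdot)\Vert_Q\lessapprox1,\qquad\Vert\sF_i\varphi\Vert_{L^2(\nu_i)}\lessapprox\Vert\varphi\Vert_Q,\qquad\Vert\varphi\Vert_{L^2(\nu_3)}\lessapprox\eta_0^{-1}\Vert\varphi\Vert_Q.
\end{equation}
In particular, $\Vert\sH\Vert\lessapprox1$, and
$$\Vert\sF_i\Vert^4\le\Vert\sF_i\sF_i^*\Vert_{HS}^2=\int\Vert\sF_i\phi_i(x,\cdot)\Vert_{L^2(\nu_i)}^2\,d\nu_i(x)\lessapprox1.$$

\noindent{\bf Step 2. A trace inequality.}
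In this step all three variances equal $2t$. Let $m_i$ be multiplication by $\sqrt t\,\partial\gamma_t(\cdot-c_i)/\gamma_{2t}(\cdot-c_i)$, where $\partial$ is the derivative that occurs in the $i$th factor of $\Lambda$. Then $\Vert m_i\Vert\lesssim1$, and
$$\Lambda=\tr\big(m_1\sF_1m_3\sF_2^*m_2\sH^*\big).$$
With $Y_i:=y(T_i)$, we claim that on the support of $\vartheta_Q$,
\begin{equation}\label{traceineq}
|\Lambda|\lessapprox\sum_ss^2\kappa\sum_{i=1}^3\tr(Y_im_iY_im_i).
\end{equation}

Decompose the three operators according to their singular values. The block $s$ of $\sF_i$ has singular values in $(s/2,s]$, and the block $s$ of $\sH$ has singular values in $(\kappa(s/2),\kappa(s)]$. For $s=1$, omit the upper bound. Group the terms of the trace by the largest $s$ that occurs and by the first operator at which it occurs. After a cyclic permutation, each group has the form
$$\tr\big(X\,m\,X'\,m'\,X''\,m''\big).$$
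Here $X$ is the block $s$ of one operator, and $X'$, $X''$ are sums of blocks of the other two with index at most $s$. Let $\theta,\theta',\theta''$ be the corresponding thresholds, which are $s,s,\kappa$ in some order.

Let $\mathsf{P}$ and $\mathsf{P}'$ be the projections onto the ranges of $X$ and $X^*$. The modulus of the trace is at most
$$\Vert X\Vert\,\Vert m'\Vert\,\Vert\mathsf{P}'mX'\Vert_{HS}\,\Vert X''m''\mathsf{P}\Vert_{HS}.$$
Suppose that $m=m_i$. Since $\kappa(s/2)\ge\kappa(s)/4$ and $y$ is operator monotone, we have $\mathsf{P}'\lesssim Y_i$ and $X'X'^*\lessapprox\theta'^2Y_i$ as operators. For $s=1$, the second inequality uses the norm bounds from Step 1. Consequently,
$$\Vert\mathsf{P}'mX'\Vert_{HS}^2=\tr\big(\mathsf{P}'m_iX'X'^*m_i\big)\lessapprox\theta'^2\tr(Y_im_iY_im_i).$$
The other Hilbert--Schmidt norm is estimated in the same way, and $\Vert X\Vert\lessapprox\theta$. This proves \eqref{traceineq}.

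\medskip

\noindent{\bf Step 3. A differential inequality.}
Define
\begin{align*}
\DD_1&:=\Delta_{c_1}+2\Delta_{c_2}+2\Delta_{c_3}+7\,\nabla_{c_2}\cdot\nabla_{c_3},\\
\DD_2&:=2\Delta_{c_1}+\Delta_{c_2}+2\Delta_{c_3}-7\,\nabla_{c_1}\cdot\nabla_{c_3},\\
\DD_3&:=2\Delta_{c_1}+2\Delta_{c_2}+\Delta_{c_3}+7\,\nabla_{c_1}\cdot\nabla_{c_2}.
\end{align*}
Each of these acts as $-2\Delta_e$ on functions of $e=c_1-c_2+c_3$. Hence
\begin{equation}\label{adjoint}
(2\partial_t+\DD_i)\,\gamma_{2t}(e)=0.
\end{equation}
We claim that, with $Y_i$ and $m_i$ as in Step 2,
\begin{equation}\label{dissipation}
\tr(Y_im_iY_im_i)\lesssim t\,(-2\partial_t+\DD_i)\,\EE_i.
\end{equation}
The three cases are alike, and we take $i=3$.

On the fixed space $L^2(\mu\,dz)$, let $A$ be multiplication by $\gamma_t(\cdot-c_3)$. Let $S=S_1+S_2$, where
$$S_j:=s^{-2}\int\phi_j(x,\cdot)\otimes\phi_j(x,\cdot)\,U_j(x)\gamma_{2t}(x-c_j)\,dx.$$
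The operators $A$ and $S$ depend smoothly on $(t,c)$, in operator norm and in trace norm respectively. They satisfy $2\partial_tA=\Delta_{c_3}A$ and $2\partial_tS_j=2\Delta_{c_j}S_j$, and
$$\Psi(T_3)=\tr(AS)-\log\det(1+AS).$$
The second differential of the right-hand side is $\tr(ZA'ZA')$ in the variable $A$ and $\tr(XS'XS'')$ in the variable $S$, where
$$Z:=S^{1/2}\big(1+S^{1/2}AS^{1/2}\big)^{-1}S^{1/2},\qquad X:=A^{1/2}\big(1+A^{1/2}SA^{1/2}\big)^{-1}A^{1/2}.$$
Summing over the $n$ coordinates in each dot product, put
$$\HH_{33}:=\tr\big(Z\nabla_{c_3}A\cdot Z\nabla_{c_3}A\big),\qquad\HH_{jj'}:=\tr\big(X\nabla_{c_j}S_j\cdot X\nabla_{c_{j'}}S_{j'}\big)\quad(j,j'\in\{1,2\}).$$
The operator $\DD_3$ contains no derivative that mixes $c_3$ with $c_1$ or $c_2$. The chain rule, the heat equations, and the Cauchy--Schwarz inequality therefore give
$$(-2\partial_t+\DD_3)\Psi(T_3)=\HH_{33}+2\HH_{11}+2\HH_{22}+7\HH_{12}\ge\HH_{33}-\tfrac32(\HH_{11}+\HH_{22}).$$
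Now perform the same computation with $S_1$ in place of $S$. There is no mixed term, and $X$ increases, so $(-2\partial_t+\DD_3)\Psi(T_3')\ge2\HH_{11}$. Likewise $(-2\partial_t+\DD_3)\Psi(T_3'')\ge2\HH_{22}$. Adding the three inequalities yields
$$(-2\partial_t+\DD_3)\EE_3\ge\HH_{33}.$$

Finally, let $\tilde A$ be multiplication by $\gamma_{2t}(\cdot-c_3)$, and let $\tilde Z$ be the operator $Z$ formed with $\tilde A$. Since $A\le2^{n/2}\tilde A$, we have $\tilde Z\le2^{n/2}Z$. Under the natural identification of $L^2(\nu_3)$ with $L^2(\mu\,dz)$, the operator $Y_3$ of Step 2 equals $\tilde A^{1/2}\tilde Z\tilde A^{1/2}$. Thus
$$\tr(Y_3m_3Y_3m_3)=t\,\tr\big(\tilde Z\,\partial_{c_{3,l}}A\,\tilde Z\,\partial_{c_{3,l}}A\big)\le2^nt\,\HH_{33},$$
which proves \eqref{dissipation}.

\medskip

\noindent{\bf Step 4. Changing the data.}
Write $\EE_{i,Q}$ for the energy formed with the data of $Q$. We claim that where the supports of $\vartheta_Q$ and $\vartheta_{Q'}$ overlap,
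\begin{equation}\label{lipschitz}
|\EE_{i,Q}-\EE_{i,Q'}|\lessapprox\kappa^{-2}d(Q,Q').
\end{equation}
We may assume that one of the two cells lies in $\QQ$. Both sets of data then satisfy (B1)--(B3) at $Q$ with $CL$ in place of $L$. These conditions are separate for the indices $1$ and $2$, and they are convex in $(F_i,U_i)$, because $(a,U)\mapsto a^2/U$ is convex. We may therefore move one pair at a time along a line segment, with \eqref{admissible} valid throughout. By symmetry, consider $(F_1,U_1)$, and denote differentiation along the segment by a dot.

Each of the operators $T_i,T_i',T_i''$ that changes has the same nonzero spectrum as an operator
$$\GG=\GG_0+\int V_x\otimes V_x\,d\nu_1(x),\qquad V_x:=\Big(\frac{\varepsilon\,\phi_1(x,\cdot)}s,\ \frac{\varepsilon'H(x,\cdot)}\kappa\Big),$$
on the fixed space $L^2(\nu_3)\oplus L^2(\nu_2)$. Here $\varepsilon,\varepsilon'\in\{0,1\}$, and $\GG_0$ is one of $0$, $s^{-2}\sF_2^*\sF_2\oplus0$, and $0\oplus s^{-2}\sF_2\sF_2^*$. For the operators at the vertex $1$, this follows by passing from $\mathsf{V}\mathsf{V}^*$ to $\mathsf{V}^*\mathsf{V}$.

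Let $Y:=y(\GG)$ and $|V|_Y^2:=\langle YV,V\rangle$. Since $Y\le\GG$ and $Y\le1$, \eqref{admissible} gives
$$\big|(\varphi/s,0)\big|_Y^2\le\min\Big\{\frac{\Vert\sF_1\varphi\Vert_2^2+\Vert\sF_2\varphi\Vert_2^2}{s^4},\ \frac{\Vert\varphi\Vert_2^2}{s^2}\Big\}\lessapprox\kappa^{-2}\Vert\varphi\Vert_Q^2.$$
Also $|(0,H(x,\cdot)/\kappa)|_Y\lessapprox\kappa^{-1}$, and hence $|V_x|_Y\lessapprox\kappa^{-1}$. In the interior of the segment,
$$U_1\dot V_x=\Big(\frac{\varepsilon}{s}\big(\dot F_1-\dot U_1\phi_1\big)(x,\cdot),\ 0\Big),$$
and the derivative of $\Psi(\GG)$ equals
$$\int\Big(\dot U_1(x)\,|V_x|_Y^2+2\big\langle YV_x,U_1\dot V_x\big\rangle\Big)\gamma_{t_1}(x-c_1)\,dx.$$
By the Cauchy--Schwarz inequality for $|\cdot|_Y$, its modulus is
$$\lessapprox\kappa^{-2}\int\Big(|\dot U_1(x)|+\Vert\dot F_1(x,\cdot)\Vert_Q\Big)\rho_{1,Q}(x)\,dx.$$
Integrating along the segment proves \eqref{lipschitz}.

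\medskip

\noindent{\bf Step 5. Summation.}
Powers of $1+|e|/\sqrt t$ are absorbed when $\gamma_t(e)$ is replaced by $\gamma_{2t}(e)$. By \eqref{traceineq} and \eqref{dissipation},
$$\sum_{Q\in\QQ}\fA_Q\lesssim L^C\sum_ss^2\kappa\sum_{i=1}^3\sum_Q\int\vartheta_Q\,\gamma_{2t}(e)\,(-2\partial_t+\DD_i)\EE_{i,Q}\,dc\,dt.$$
For fixed $s$ and $Q$, the energy and its derivatives are bounded on the support of $\vartheta_Q$, so we may integrate by parts. Put
$$\Xi_Q:=(2\partial_t+\DD_i)\big(\vartheta_Q\gamma_{2t}(e)\big).$$
Then $|\Xi_Q|\lesssim t^{-1}\gamma_{4t}(e)$, and $\sum_Q\Xi_Q=0$ by \eqref{adjoint}. Inserting the partition of unity once more and using \eqref{lipschitz}, we get
$$\sum_Q\int\EE_{i,Q}\,\Xi_Q=\sum_{Q\sim Q'}\int\vartheta_{Q'}\big(\EE_{i,Q}-\EE_{i,Q'}\big)\,\Xi_Q\lesssim L^C\kappa^{-2}\sum_{Q\sim Q'}|Q|\,d(Q,Q').$$
Since
$$\sum_s\frac{s^2}{\kappa}=\sum_s\frac{s}{\max\{s,\eta_0\}}\lesssim\log(1/\eta_0),$$
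the proposition follows. \qed

\end{document}
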